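\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\def\ee{\mathbb{E}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\e{\mathrm{e}}
\def\d{\mathrm{d}}
\def\i{\mathrm{i}}
\def\del{\partial}
\def\1{\boldsymbol{1}}
\def\Var{\mathrm{Var}}
\def\Cov{\mathrm{Cov}}
\def\Re{\mathrm{Re}\,}
\def\ev{\mathrm{ev}}
\def\eps{\varepsilon}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\sfc{\mathsf{c}}
\def\sfm{\mathsf{m}}
\def\remark{\noindent{\bf Remark. }}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Fibonacci and golden mean exponents for\\ interacting diffusions in equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

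\begin{abstract}
We determine the fluctuation exponents of stationary systems of interacting diffusions with several conserved quantities, when the characteristic speeds are distinct and no normal mode is coupled to itself. Each dynamical exponent is either a ratio $2,\frac32,\frac53,\frac85,\dots$ of consecutive Fibonacci numbers or the golden mean, as predicted by nonlinear fluctuating hydrodynamics, and all of these values occur.

The potential is fixed, and no integrability, monotonicity or weak coupling is assumed. The proof rests on an approximate hierarchy for the averaged derivatives of the resolvent, for which we establish an a priori estimate by induction on the scale.
\end{abstract}

\section{Introduction}

In this paper, we compute the order of the height fluctuations, and the relaxation time of each Fourier mode, for the vector-valued version of a model of Brownian motions interacting through a potential. The scalar model was studied by Landon, Noack and Sosoe \cite{LNS}. Landon and Sosoe \cite{LS} then showed that, for a class of convex potentials, its height function has the upper tail of the Kardar-Parisi-Zhang (KPZ) class. Their result requires the macroscopic current to have non-zero curvature, a condition which they expect to be necessary.

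Our starting point is the question of what replaces KPZ behavior when this condition fails. With one conserved quantity, the system should simply be diffusive up to logarithms. With several, nonlinear fluctuating hydrodynamics predicts something much richer. A mode whose own curvature vanishes can still be driven by the energy of a second mode moving at a different speed. If the second mode has dynamical exponent $z$, the first should have exponent $1+1/z$. Iterating this rule produces the \emph{Fibonacci family} of universality classes of Popkov, Schadschneider, Schmidt and Sch\"utz \cite{PSSS}. Two modes which drive each other should both have exponent $(1+\sqrt5)/2$ \cite{SS,PSS}.

Our contribution is a proof of these exponents for every coupling pattern without self-coupling. The main observation is that the mechanism behind the rule $z\mapsto1+1/z$ links wave numbers which are separated by a power. Each scale is therefore controlled by much smaller ones, and the exponents can be reached in finitely many steps, up to an arbitrarily small error.

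\subsection{Main Results}

Let $V:\rr^d\to\rr$ be smooth and uniformly convex, with gradient $V'$. Our full assumptions are in Definition \ref{def:V}. For $\theta\in\rr^d$, consider the diffusions $u_j(t)\in\rr^d$ given by
\begin{align}\label{eqn:sys}
\d u_1&=-V'(u_1)\,\d t-\theta\,\d t+\d B_0+\d B_1,\notag\\
\d u_j&=-V'(u_j)\,\d t+V'(u_{j-1})\,\d t+\d B_j-\d B_{j-1},\qquad j\ge2,
\end{align}
where the $B_j$ are independent standard Brownian motions in $\rr^d$. We take the $u_j(0)$ to be iid with law $\nu_\theta\propto\e^{-V(u)-\theta\cdot u}\d u$, which makes the system stationary. The \emph{height function} is
\[
W^\theta_{N,t}:=\sum_{j=1}^Nu_j(t)-B_0(t)+\theta t\in\rr^d .
\]
For $d=1$ these are the equations and the observable of \cite{LNS,LS}.

Let $e_1,\dots,e_d$ be an orthonormal eigenbasis for the covariance matrix of $\nu_\theta$, with eigenvalues $\sigma_\alpha^2$. The components $u^\alpha:=e_\alpha\cdot(u-\ee u)$ are the \emph{normal modes}, and mode $\alpha$ travels at speed $v_\alpha:=\sigma_\alpha^{-2}$. The Hessian of the macroscopic current in this basis is $-v_\alpha v_\beta v_\gamma\kappa_{\alpha\beta\gamma}$, where
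\[
\kappa_{\alpha\beta\gamma}:=\int u^\alpha u^\beta u^\gamma\,\d\nu_\theta .
\]
We assume throughout that
\begin{equation}\label{eqn:assump}
v_\alpha\ne v_\beta\ \text{ for }\alpha\neq\beta,\qquad\qquad\kappa_{\alpha\alpha\alpha}=0\ \text{ for all }\alpha .
\end{equation}
The second condition says that the curvature condition of \cite{LS} fails for each mode. Let $I_\alpha:=\{\beta:\kappa_{\alpha\beta\beta}\ne0\}$ be the set of modes which drive mode $\alpha$, and define $z_1,\dots,z_d\in[\frac32,2]$ by
\begin{equation}\label{eqn:z}
z_\alpha=2\ \text{ if }I_\alpha=\emptyset,\qquad\qquad z_\alpha=\min_{\beta\in I_\alpha}\Big(1+\frac1{z_\beta}\Big)\ \text{ otherwise.}
\end{equation}
The right side is a contraction of $[\frac32,2]^d$ in the supremum norm, so there is exactly one solution. If we start from $\alpha$ and follow minimizers, we either reach a mode with $I_\beta=\emptyset$ or enter a cycle. In the first case $z_\alpha$ is a ratio of consecutive Fibonacci numbers. In the second it is the golden mean.

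Our first result gives the order of the height fluctuations along each characteristic.

\begin{thm}\label{thm:height}
Let $V$ be admissible and assume \eqref{eqn:assump}. For each $\alpha$, along the characteristic direction $t=\sigma_\alpha^2N$,
\[
\Var\big(e_\alpha\cdot W^\theta_{N,t}\big)=N^{1/z_\alpha+o(1)}\qquad\text{as }N\to\infty .
\]
\end{thm}

For example, if $d=2$ and $\kappa_{112}\kappa_{122}\neq0$, both variances are $N^{(\sqrt5-1)/2+o(1)}$. For comparison, the KPZ order is $N^{2/3}$ and the diffusive order is $N^{1/2}$.

Our second result identifies $z_\alpha$ as the dynamical exponent of mode $\alpha$. The system extends to a space-time stationary one indexed by $\zz$ (see Section \ref{sec:model}), and we set
\[
S_\alpha(x,t):=v_\alpha\,\ee\big[u^\alpha_x(t)\,u^\alpha_0(0)\big],\qquad\hat S_\alpha(k,t):=\sum_{x\in\zz}\e^{-\i kx}S_\alpha(x,t).
\]

\begin{thm}\label{thm:corr}
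Under the same assumptions, for every $\eps>0$ there is a $C>0$ so that for all $t\ge1$ and $0<|k|<\pi$,
\begin{align}
\big|\e^{\i kv_\alpha t}\hat S_\alpha(k,t)-1\big|&\le Ct^\eps\big(t|k|^{z_\alpha}\big)^{1/2},\label{eqn:frozen}\\
\frac1t\int_0^t|\hat S_\alpha(k,r)|^2\,\d r&\le Ct^\eps\big(t|k|^{z_\alpha}\big)^{-1/2}.\label{eqn:damped}
\end{align}
Moreover, as $t\to\infty$,
\begin{equation}\label{eqn:moment}
\sum_x(x-v_\alpha t)^2S_\alpha(x,t)=t^{3-z_\alpha+o(1)} .
\end{equation}
\end{thm}

Thus a wave of wave number $k$ is transported unchanged up to time $|k|^{-z_\alpha+o(1)}$, and is damped after that time. Both theorems follow from the resolvent bounds in Theorem \ref{thm:tech}.

Every coupling pattern occurs. Let $\mu$ be a centered Gaussian density with distinct variances, and let $\kappa$ be any symmetric tensor. Choose $\chi\in C_c^\infty(\rr^d)$ so that the moments of $\chi\mu$ of order at most two vanish and those of order three are given by $\kappa$. For small fixed $\eps$, the potential $V=-\log((1+\eps\chi)\mu)$ is admissible, and at $\theta=0$ its third moments are $\eps\kappa$. If the only non-zero entries are $\kappa_{\alpha+1,\alpha,\alpha}$ and their permutations, then $(z_1,z_2,z_3,z_4,\dots)=(2,\frac32,\frac53,\frac85,\dots)$.

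Finally, we note two limitations. We obtain the exponents, but not the L\'evy scaling functions predicted in \cite{SS,PSSS}. We also do not treat systems containing a self-coupled (KPZ) mode, for which the separation of scales used here is absent.

\subsection{Previous results}

Nonlinear fluctuating hydrodynamics for several conserved quantities was developed by van Beijeren \cite{vB} and Spohn \cite{Sp}. The golden mean class was found for two conserved quantities by Spohn and Stoltz \cite{SS} and by Popkov, Schmidt and Sch\"utz \cite{PSS}, and the general rule \eqref{eqn:z} is from \cite{PSSS}. These works rely on mode-coupling approximations and simulations.

The exponent $\frac32$ has been established, together with the L\'evy limit, for the energy in harmonic chains with conservative noise, by Jara, Komorowski and Olla \cite{JKO} and by Bernardin, Gon\c{c}alves and Jara \cite{BGJ}. There the driving modes evolve linearly. The result persists when the anharmonicity vanishes with the scaling parameter \cite{BGJS}. For a fixed anharmonic potential, non-matching bounds on the current correlations were obtained in \cite{BBO,BG}. Multi-component systems have also been studied under weak asymmetry, where the limits are Burgers or Ornstein-Uhlenbeck equations \cite{BFS,CGMO}. To our knowledge, the golden mean exponent has not been derived before in any model, nor have the higher Fibonacci ratios been shown to arise from \eqref{eqn:z}.

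The idea of studying a resolvent one polynomial degree at a time goes back to Landim, Quastel, Salmhofer and Yau \cite{LQSY} and to Yau \cite{Y}. Quastel and Valk\'o \cite{QV} applied it to lattice gases with one conserved quantity, including those with vanishing curvature. It has recently led to sharp results in the critical dimension \cite{CMT,M}. These works use a Bernoulli or Gaussian invariant measure and the associated chaos decomposition.

Our invariant measure has no such structure, and we do not truncate the resolvent equation. We estimate the true solution instead. The reduction to quadratic couplings in Section \ref{sec:deriv} is a form of the second order Boltzmann-Gibbs principle of Gon\c{c}alves and Jara \cite{GJ}. The estimate in Section \ref{sec:apriori} measures the distance to the linear dispersion relation, in the manner of Bourgain \cite{Bo}. The step in which a slow component is recovered from the equation for a more strongly damped one is in the spirit of hypocoercivity \cite{Vi}.

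\subsection{Organization of paper}

In Section \ref{sec:model} we define the model and state the resolvent bounds. In Section \ref{sec:deriv} we derive the hierarchy satisfied by the averaged derivatives of the resolvent. Section \ref{sec:apriori} contains the main a priori estimate. The main results are deduced in Section \ref{sec:proofs}, with the help of an elementary Tauberian statement proven in Appendix \ref{a:taub}.

\section{Diffusion model and statement of results}\label{sec:model}

\begin{defn}\label{def:V}
A smooth function $V:\rr^d\to\rr$ is admissible if its Hessian satisfies $c\le V''\le C$ for some $c,C>0$, and each of its derivatives of order three or more is bounded.
\end{defn}

Subtracting means changes $V(u)$ into $V(u+\ee u)+\theta\cdot u$, and the equations are covariant under rotations. We therefore assume from now on that $\theta=0$, that $\nu=\e^{-V}\d u$ is a centered probability measure, and that the $e_\alpha$ are the coordinate vectors.

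\subsection{Stationarity}

Set $h_0:=-B_0$ and $h_j:=h_0+u_1+\dots+u_j$. Then $W_{N,t}=h_N(t)$, and
\begin{equation}\label{eqn:h}
\d h_j=-V'(u_j)\,\d t+\d B_j,\qquad u_j=h_j-h_{j-1}.
\end{equation}
We recall the Burke property, following O'Connell and Yor \cite{OY}. The process $u_1$ is a reversible diffusion driven by $B_0+B_1$, and
\[
h_1(t)-h_1(0)=\frac12\big(B_1(t)-B_0(t)\big)+\frac12\Big(u_1(t)-u_1(0)-\int_0^tV'(u_1(r))\,\d r\Big).
\]
The first bracket is independent of $u_1$. By reversibility, the second bracket, read backwards from a time $T$, is a Brownian motion of variance two which is independent of $u_1(T)$. Hence $h_1-h_1(0)$ is a standard Brownian motion whose values up to time $T$ are independent of $u_1(T)$.

By induction, the product measure is invariant, and $(h_j)_{j\ge1}$ is a copy of $(h_j)_{j\ge0}$ up to an additive constant. So the system extends to a solution of \eqref{eqn:h} for $j\in\zz$, stationary in space and time. For each $x$, the process $h_x-h_x(0)$ is a Brownian motion independent of $(u_j(0))_{j>x}$. Since $V'$ is Lipschitz, Gronwall's inequality gives $|S_\alpha(x,t)|\le C\e^{Ct-|x|}$, and of course $|S_\alpha|\le1$.

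The following identity is well known for particle systems \cite{PS,BS}.

\begin{lem}\label{lem:var}
We have $\Var(e_\alpha\cdot W_{N,t})=\sigma_\alpha^2\sum_x|x-N|\,S_\alpha(x,t)$.
\end{lem}

\begin{proof}
Let $F(N):=\Var(h^\alpha_N(t)-h^\alpha_0(0))$ for $N\in\zz$. By translation invariance, the second difference of $F$ is $2\sigma_\alpha^2S_\alpha(N,t)$, as is that of the right side. It suffices to check equality for $N\le0$, where the Burke property gives $F(N)=t+|N|\sigma_\alpha^2$.

We have $S_\alpha(x,t)=0$ for $x<0$, and conservation of $\sum_xu_x$ gives $\sum_xS_\alpha(x,t)=1$. It also gives
\[
\frac{\d}{\d t}\sum_xxS_\alpha(x,t)=v_\alpha\sum_x\Cov\big(\del_\alpha V(u_0(t)),u_x^\alpha(0)\big)=v_\alpha\ee\big[u_0^\alpha\,\del_\alpha V(u_0)\big]=v_\alpha .
\]
So the right side also equals $t+|N|\sigma_\alpha^2$ for $N\le0$.
\end{proof}

\subsection{Generator}

We write $\langle F,G\rangle:=\int FG\,\d\nu^{\otimes\zz}$, without complex conjugation, and $\|\cdot\|$ for the $L^2$ norm. For $\xi=(x,\alpha)\in\zz\times\{1,\dots,d\}$ let
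\[
\del_\xi:=\frac{\del}{\del u^\alpha_x},\qquad\del_\xi^*:=\del_\alpha V(u_x)-\del_\xi,\qquad\nabla_\xi:=\del_{(x,\alpha)}-\del_{(x+1,\alpha)} .
\]
The operators $\del^*_\xi$ are the adjoints of the $\del_\xi$, and they commute with each other. By It\^o's formula, the generator of $(u_x)_{x\in\zz}$ is
\begin{equation}\label{eqn:L}
L=-\sum_\xi\del_\xi^*\nabla_\xi .
\end{equation}
Its adjoint $L^*$ generates the system reflected in space.

Smooth local functions form a core for both operators. Indeed, if $F$ is smooth and local with bounded derivatives, the first and second derivatives of $\e^{tL}F$ are bounded and decay exponentially in the sites involved. The conditional expectations of $\e^{tL}F$ on finite intervals therefore converge to it in the graph norm. In particular, on the domain of $L^*$,
\begin{equation}\label{eqn:dirichlet}
-\Re\langle\bar f,L^*f\rangle=\frac12\sum_\xi\|\nabla_\xi f\|^2 .
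\end{equation}

\subsection{Resolvent bounds}

For $\lambda>0$ and $\omega\in\rr$ define
\[
G_\alpha(k,\lambda,\omega):=\lambda\int_0^\infty\e^{-\lambda t+\i\omega t}\hat S_\alpha(k,t)\,\d t,\qquad R_\alpha(k,\lambda):=\lambda\big(1-\Re G_\alpha(k,\lambda,v_\alpha k)\big).
\]
The quantity $R_\alpha$ is the damping rate of the wave number $k$, measured over times of order $1/\lambda$. Its predicted order is $\min\{\lambda,r_\alpha\}$, where
\[
r_\alpha=r_\alpha(k,\lambda):=k^2(|k|+\lambda)^{z_\alpha-2}.
\]

\begin{thm}\label{thm:tech}
Let $V$ be admissible and assume \eqref{eqn:assump}. For every $\eps>0$ there is a $\lambda_0>0$ so that for $\lambda\le\lambda_0$ and $0<|k|<\pi$,
\begin{equation}\label{eqn:R}
\lambda^\eps\min\{\lambda,r_\alpha\}\le R_\alpha(k,\lambda)\le\lambda^{-\eps}\min\{\lambda,r_\alpha\}.
\end{equation}
If in addition $|k|\ge\lambda$, then
\begin{equation}\label{eqn:G}
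\sup_{\omega\in\rr}|G_\alpha(k,\lambda,\omega)|\le\lambda^{-\eps}\big(\lambda/|k|^{z_\alpha}\big)^{1/2}.
\end{equation}
\end{thm}

\section{Derivatives}\label{sec:deriv}

Fix a mode $\alpha_0$, a wave number $0<|k|<\pi$, a frequency $\omega\in\rr$ and $0<\lambda\le\frac13$. Put $\ell:=(\log(1/\lambda))^{1/2}$. Let $\varphi$ be a rapidly decreasing sequence whose Fourier transform is supported in $[k-\eta,k+\eta]\subset(-\pi,\pi)$, with $\eta\le|k|/2$. Define
\[
Y:=\sum_x\varphi_xu_x^{\alpha_0},\qquad f:=\lambda(\lambda-\i\omega-L^*)^{-1}Y,\qquad\zeta:=Y-f,
\]
with $\varphi$ normalized so that $\|Y\|=1$. Then $\|f\|\le1$, and \eqref{eqn:dirichlet} gives
\begin{equation}\label{eqn:B}
\B^2:=\lambda\big(1-\Re\langle\bar Y,f\rangle\big)=\lambda\|\zeta\|^2+\frac12\sum_\xi\|\nabla_\xi f\|^2\le2\lambda .
\end{equation}
As $\eta\to0$, we have $\langle\bar Y,f\rangle\to G_{\alpha_0}(k,\lambda,\omega)$. No constant below depends on $k,\omega,\lambda,\eta$ or $\varphi$. Constants may depend on $V$ and on the degree $n$.

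\subsection{Averaged derivatives}

Our unknowns are the symmetric kernels
\[
f_n(\xi_1,\dots,\xi_n):=\langle f,\del^*_{\xi_1}\cdots\del^*_{\xi_n}1\rangle=\ee[\del_{\xi_1}\cdots\del_{\xi_n}f],\qquad n\ge1 .
\]
We use the same symbol for their Fourier transforms in the sites, taken with the factor $\e^{-\i\sum q_ix_i}$. These are functions of a \emph{state}
\[
s=\big((\alpha_1,q_1),\dots,(\alpha_n,q_n)\big),\qquad q_i\in(-\pi,\pi],
\]
which we think of as $n$ particles with types $\alpha_i$ and momenta $q_i$. Momenta are added modulo $2\pi$, and $|s|:=\max_i|q_i|$. The $\ell^2$ norm of a kernel is denoted by $\|\cdot\|$, and its $L^2$ norm over a set $A$ of states by $\|\cdot\|_A$. By translation covariance, every kernel formed from $f$ or $\zeta$ below vanishes unless the total momentum lies in $[k-\eta,k+\eta]$. We only consider such states.

Call a smooth function \emph{tempered} if it and all its derivatives grow at most polynomially.

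\begin{lem}\label{lem:bessel}
Let $\Phi(y)$, for $y=(\xi_1,\dots,\xi_n)$, be a bounded family in $L^2$. Suppose that each $\Phi(y)$ is a product, over the distinct sites $x$ appearing in $y$, of centered functions of $u_x$. Then $\sum_y|\langle g,\Phi(y)\rangle|^2\le C\|g\|^2$ for all $g\in L^2$.

This applies to $\Phi(y)=\del^*_{\xi_1}\cdots\del^*_{\xi_n}\prod_iF_i(u_{x_i})$, for any fixed tempered functions $F_i$.
\end{lem}

\begin{proof}
The functions $\Phi(y)$ and $\Phi(y')$ are orthogonal unless $y$ and $y'$ contain the same set of sites. Each set of sites arises from a bounded number of $y$.
\end{proof}

The discrete gradient of $f_n$ in its last variable is, up to sign, the kernel of degree $n-1$ of $\nabla_{\xi_n}f$. Also, the kernels $Y_n$ of $Y$ vanish for $n\ge2$. So Lemma \ref{lem:bessel} and \eqref{eqn:B} give
\begin{equation}\label{eqn:bare}
\big\||s|f_n\big\|\le C\B,\qquad\qquad\|f_n-Y_n\|\le C\lambda^{-1/2}\B .
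\end{equation}
Given a state $s$, let $s^{i}_{\beta\gamma}(p)$ be the state in which particle $i$ is replaced by the two particles $(\beta,p)$ and $(\gamma,q_i-p)$. Since $|s^i_{\beta\gamma}(p)|\ge\frac12\max\{|s|,|p|\}$, Cauchy-Schwarz and \eqref{eqn:bare} give
\begin{equation}\label{eqn:trace}
\Big\||s|^{1/2}\int\big|f_{n+1}(s^i_{\beta\gamma}(p))\big|\,\d p\Big\|\le C\B .
\end{equation}

\subsection{Expansion in diagrams}

We will test the resolvent equation against the normalized Appell polynomials
\[
U(\xi_1,\dots,\xi_n):=\prod_{i=1}^n\Big(v_{\alpha_i}\frac{\del}{\del a_{\xi_i}}\Big)\,\frac{\e^{a\cdot u}}{\ee\,\e^{a\cdot u}}\,\bigg|_{a=0},\qquad a\cdot u=\sum_{x,\alpha}a_{(x,\alpha)}u_x^\alpha .
\]
They factorize over distinct sites into centered functions, so Lemma \ref{lem:bessel} applies to them. Write $\hat\xi_i$ for the list $\xi_1,\dots,\xi_n$ with $\xi_i$ omitted. Then $\del_\xi U(\xi_1,\dots,\xi_n)=\sum_iv_{\alpha_i}\1_{\{\xi=\xi_i\}}U(\hat\xi_i)$, and so by \eqref{eqn:L},
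\begin{equation}\label{eqn:LU}
LU(\xi_1,\dots,\xi_n)=-\sum_{i=1}^nv_{\alpha_i}\big(\del^*_{(x_i,\alpha_i)}-\del^*_{(x_i-1,\alpha_i)}\big)U(\hat\xi_i).
\end{equation}

To express $\langle f,U\rangle$ through the kernels $f_m$, introduce commuting indeterminates $X_\xi$. For polynomials in these indeterminates whose coefficients are tempered local functions, define the linear map
\[
\ev\big(F\,X_{\xi_1}\cdots X_{\xi_j}\big):=\del^*_{\xi_1}\cdots\del^*_{\xi_j}F .
\]

\begin{lem}\label{lem:expansion}
There is a translation covariant family of polynomials $\sfc(\xi_B)$, indexed by finite lists $\xi_B=(\xi_i)_{i\in B}$, so that
\begin{equation}\label{eqn:expansion}
U(\xi_1,\dots,\xi_n)=\ev\sum_\pi\prod_{B\in\pi}\sfc(\xi_B),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,n\}$. The polynomial $\sfc(\xi_B)$ vanishes unless all the sites in $\xi_B$ are equal to one site $x$. In that case it involves only the $X_{(x,\beta)}$ and tempered functions of $u_x$, it has no term of degree zero, and its terms of degree one and two have constant coefficients. Moreover,
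\begin{align}
\sfc\big((x,\alpha)\big)&=X_{(x,\alpha)}+\frac{v_\alpha}2\sum_{\beta,\gamma}\kappa_{\alpha\beta\gamma}X_{(x,\beta)}X_{(x,\gamma)}+(\text{degree}\ge3),\label{eqn:c1}\\
\sfc\big((x,\alpha),(x,\beta)\big)&=v_\alpha v_\beta\sum_\gamma\kappa_{\alpha\beta\gamma}X_{(x,\gamma)}+(\text{degree}\ge2).\label{eqn:c2}
\end{align}
\end{lem}

\begin{proof}
Any tempered $F$ on $\rr^d$ can be written as $F=\ee F+\sum_\beta\del_\beta^*F^\beta$ with tempered $F^\beta$. Indeed, take $F^\beta=\int_0^\infty\del_\beta\mathcal P_tF\,\d t$, where $\mathcal P_t$ is the semigroup generated by $-\sum_\beta\del_\beta^*\del_\beta$. Since $V$ is admissible, all derivatives of the associated stochastic flow in the initial point decay exponentially in $t$, so $F^\beta$ is tempered.

Apply this three times to $U(\xi_B)$, when all the sites in $\xi_B$ are equal. We get $U(\xi_B)=\ev\,\sfm(\xi_B)$, where $\sfm(\xi_B)$ has terms of degree one, two and three, and only those of degree three have non-constant coefficients. Pairing with $u^\beta$ and $u^\beta u^\gamma$ shows that its terms of degree one and two are
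\[
\sum_\beta\langle U(\xi_B),u_x^\beta\rangle X_{(x,\beta)}+\frac12\sum_{\beta,\gamma}\langle U(\xi_B),u_x^\beta u_x^\gamma\rangle X_{(x,\beta)}X_{(x,\gamma)} .
\]
Define $\sfc$ for such lists recursively by the moment-cumulant relation $\sfm(\xi_B)=\sum_\pi\prod_{B'\in\pi}\sfc(\xi_{B'})$, and set it to zero for all other lists. The stated properties follow by induction on $|B|$. Finally, $\ev$ is multiplicative on polynomials attached to different sites, which gives \eqref{eqn:expansion}.
\end{proof}

A \emph{diagram} $\D$ is a partition $\pi$ together with a choice of one monomial of $\sfc(\xi_B)$ for each block $B$. Let $\D f$ be the kernel obtained by pairing $f$ with the corresponding term of \eqref{eqn:expansion}, so that $\langle f,U\rangle=\sum_\D\D f$. If $\D$ has $b$ blocks and total degree $j$, we set
\[
\mathfrak e_1:=n-b\ge0,\qquad\mathfrak e_2:=j-b\ge0 .
\]
We call an index $i$ \emph{plain} if $\{i\}$ is a block and its monomial is $X_{\xi_i}$. For a state $s$, let $q_B$ be the total momentum of the block $B$, and let $Q:=\max_B|q_B|$.

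\begin{lem}\label{lem:diagram}
If $\mathfrak e_2\ge2$, then $\|\D f\|\le C\ell\B$. If $\mathfrak e_2\le1$, then for all $P>0$,
\[
\big\|Q^{1-\mathfrak e_2/2}\,\D f\big\|_{\{|s|\le P\}}\le CP^{\mathfrak e_1/2}\B .
\]
\end{lem}

\begin{proof}
Suppose $\mathfrak e_2\le1$. Then all coefficients are constant. In Fourier variables, $\D f$ is a multiple of $f_b$ evaluated at the momenta $q_B$, or of the integral of $f_{b+1}$ over the splittings of one of these momenta. With the $q_B$ fixed, the remaining $\mathfrak e_1$ momenta range over a set of measure at most $CP^{\mathfrak e_1}$. The claim follows from \eqref{eqn:bare} and \eqref{eqn:trace}.

Now suppose $\mathfrak e_2\ge2$, and let $F_B$ be the coefficient of the monomial chosen for $B$. Consider the kernel in $j$ unconstrained variables
\[
H(y_1,\dots,y_j):=\Big\langle f,\del^*_{y_1}\cdots\del^*_{y_j}\prod_BF_B\Big\rangle ,
\]
where each $F_B$ is evaluated at the site of one distinguished variable belonging to $B$. Call the other $\mathfrak e_2$ variables free. The non-zero values of $\D f$ are the values of $H$ at which each free variable sits at the same site as the distinguished variable of its block.

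Since $j\ge2$, we may replace $f$ by $-\zeta$ in $H$, and Lemma \ref{lem:bessel} gives $\lambda\|H\|^2\le C\B^2$. Taking the discrete gradient of $H$ in a free variable $y$ amounts to replacing $f$ by $\nabla_yf$ and removing $\del_y^*$. By Lemma \ref{lem:bessel} again, this gradient has norm at most $C\B$. On $\zz^2$ we have
\[
\sup|g|^2\le C\ell^2\big(\lambda\|g\|^2+\|\nabla g\|^2\big),
\]
by Cauchy-Schwarz in Fourier variables. Apply this in two of the free variables and sum over all the other variables.
\end{proof}

\subsection{The hierarchy}

The resolvent equation reads $-\i\omega f-L^*f=\lambda\zeta$. We pair it with $U$ and use \eqref{eqn:LU}. By \eqref{eqn:expansion}, the kernel $\langle f,\del^*_{\xi_i}U(\hat\xi_i)\rangle$ is the sum of $\D f$ over the diagrams in which $i$ is plain. In Fourier variables we obtain the exact identity
\begin{equation}\label{eqn:exact}
\sum_\D m_\D\,\D f=\lambda\langle\zeta,U\rangle,\qquad m_\D:=-\i\omega+\sum_{i\text{ plain}}v_{\alpha_i}(1-\e^{-\i q_i}).
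\end{equation}

From here until the end of Section \ref{sec:apriori} we assume that
\begin{equation}\label{eqn:omega}
|\omega|\le4|k|\max_\alpha v_\alpha .
\end{equation}
Then $|\omega|$ is at most a constant times the total momentum of any state under consideration, and so $|m_\D|\le CQ$.

Define the \emph{mismatch} of a state by
\[
\Omega(s):=\sum_iv_{\alpha_i}q_i-\omega ,
\]
and note that $|\Omega(s)|\le C|s|$. Let $s^\gamma_{ij}$ be the state in which particles $i$ and $j$ are replaced by the single particle $(\gamma,q_i+q_j)$. Define the splitting and merging terms
\begin{align*}
T_i(s)&:=\big(\Omega(s)-v_{\alpha_i}q_i\big)\,\frac{v_{\alpha_i}}2\sum_{\beta,\gamma}\kappa_{\alpha_i\beta\gamma}\int f_{n+1}\big(s^i_{\beta\gamma}(p)\big)\,\frac{\d p}{2\pi},\\
M_{ij}(s)&:=\big(\Omega(s)-v_{\alpha_i}q_i-v_{\alpha_j}q_j\big)\,v_{\alpha_i}v_{\alpha_j}\sum_\gamma\kappa_{\alpha_i\alpha_j\gamma}\,f_{n-1}\big(s_{ij}^\gamma\big).
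\end{align*}
We refer to the first factor in each of these as its \emph{multiplier}. The multiplier of $T_i$ is at most $C|s|$ in absolute value, and that of $M_{ij}$ is at most $C|s_{ij}^\gamma|$.

\begin{prop}\label{prop:hier}
For every $n\ge1$,
\begin{equation}\label{eqn:hier}
\Omega f_n+\sum_iT_i+\sum_{i<j}M_{ij}=-\i\lambda\langle\zeta,U\rangle+\E_n,
\end{equation}
where $\|\E_n\|_{\{|s|\le P\}}\le CP\ell\B$ for all $P>0$, and $\|\lambda\langle\zeta,U\rangle\|\le C\lambda^{1/2}\B$. Furthermore,
\begin{equation}\label{eqn:crude}
\|\Omega f_n\|_{\{|s|\le P\}}\le C\big(P^{1/2}\ell+\lambda^{1/2}\big)\B .
\end{equation}
\end{prop}

\begin{proof}
We may assume $P\le\pi$. Since $|m_\D|\le CQ\le CP$, Lemma \ref{lem:diagram} bounds the norm of $m_\D\D f$ on $\{|s|\le P\}$ by $CP\ell\B$ when $\mathfrak e_1+\mathfrak e_2\ge2$, and by $CP^{1/2}\B$ when $\mathfrak e_1+\mathfrak e_2=1$.

In the diagrams with $\mathfrak e_1+\mathfrak e_2\le1$, replace $1-\e^{-\i q_i}$ by $\i q_i$. This changes $m_\D$ by $O(Q^2)$, at a cost of $CP\B$. By \eqref{eqn:c1} and \eqref{eqn:c2}, these diagrams then sum to $\i$ times the left side of \eqref{eqn:hier}. The bound on $\langle\zeta,U\rangle$ follows from Lemma \ref{lem:bessel} and \eqref{eqn:B}, and \eqref{eqn:crude} follows by collecting these estimates.
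\end{proof}

\section{A priori bound}\label{sec:apriori}

By \eqref{eqn:bare}, the noise damps a particle of momentum $q$ at rate $q^2$. We now show that the hierarchy improves this to $|q|^{z_\alpha}$, and that a mismatch $\Omega$ acts like a damping rate $|\Omega|$. Define the \emph{level} of a state by
\[
\Gamma(s):=\max_i|q_i|^{z_{\alpha_i}} .
\]

\begin{prop}\label{prop:apriori}
Let $\eps>0$ and $n\ge1$. If $\lambda$ is small enough, then for all $\Delta\ge\lambda$ and all $\alpha$,
\[
\|f_n\|_{\{\alpha_1=\alpha,\,|q_1|\ge\Delta\}}\le\lambda^{-\eps}\Delta^{-z_\alpha/2}\B,\qquad\qquad\|f_n\|_{\{|\Omega|\ge\Delta\}}\le\lambda^{-\eps}\Delta^{-1/2}\B .
\]
\end{prop}

The idea is as follows. Let $\beta\in I_\alpha$, and split a particle of type $\alpha$ and momentum $\Delta$ into two particles of type $\beta$ with momenta of order $\Delta^{1/z_\beta}\gg\Delta$. In the equation \eqref{eqn:hier} for this pair, every term can be estimated from information at scales much larger than $\Delta$, except for the term in which the pair merges again. That term is then bounded as well, and it contains the original particle.

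\subsection{Induction hypothesis}

Fix $\delta>0$ with $1/\delta$ a large integer, and set
\[
\K:=\lambda^{-3\delta}\B .
\]
We write $A\lesssim A'$ if $A\le C\ell^CA'$ for all small $\lambda$. Here $C$ and the threshold for $\lambda$ may depend on $V$, $n$, $\delta$, and on the fixed constants used to define the sets involved. In particular, a sum over dyadic scales between a power of $\lambda$ and a constant costs nothing. Consider the statements
\begin{align}
\|f_n\|_{\{\alpha_1=\alpha,\,|q_1|\ge\Delta\}}&\lesssim\Delta^{-z_\alpha/2}\K\quad\text{for all $n$ and $\alpha$},\label{eqn:H1}\\
\|f_n\|_{\{|\Omega|\ge\Delta\}}&\lesssim\Delta^{-1/2}\K\quad\text{for all $n$}.\label{eqn:H2}
\end{align}
By symmetry, particle $1$ may be replaced by any other in \eqref{eqn:H1}. By \eqref{eqn:bare}, both left sides are at most $C\B/\Delta$. So both statements hold for $\Delta\ge\lambda^{5\delta}$.

For the rest of this section, suppose that they hold for all $\Delta\ge\Delta_0$, where $\lambda\le\Delta_0\le\lambda^{5\delta}$. Let
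\begin{equation}\label{eqn:range}
\lambda^{2\delta}\Delta_0\le\Delta\le\Delta_0 .
\end{equation}
Then
\begin{equation}\label{eqn:slack}
\lambda^{1/2}\B\le\Delta_0^{1/2}\B\le\Delta^{1/2}\K,\qquad\lambda\le\Delta^{1/2},\qquad\Delta^{2/3}\ge\lambda^{-\delta/3}\Delta_0 .
\end{equation}
A state of level at least $c\Delta$ has a particle with $|q_i|\ge(c\Delta)^{1/z_{\alpha_i}}\ge(c\Delta)^{2/3}\ge\Delta_0$. Hence the hypothesis \eqref{eqn:H1} gives, for each fixed $c>0$,
\begin{equation}\label{eqn:level}
\|f_n\|_{\{\Gamma\ge c\Delta\}}\lesssim\Delta^{-1/2}\K .
\end{equation}

For an arbitrary fixed $C_0$, let
\[
\A:=\{s:\ |\Omega(s)|\le C_0\Delta,\ \Gamma(s)\le C_0\Delta\}.
\]
On $\A$ we have $|s|\le C\Delta^{1/2}$, because $z_\alpha\le2$. By Proposition \ref{prop:hier} and \eqref{eqn:slack},
\begin{equation}\label{eqn:hierA}
\Big\|\Omega f_n+\sum_iT_i+\sum_{i<j}M_{ij}\Big\|_\A\lesssim\Delta^{1/2}\K .
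\end{equation}

\subsection{Splitting and merging terms}

\begin{lem}\label{lem:split}
We have $\|T_i\|_\A\lesssim\Delta^{1/2}\K$.
\end{lem}

\begin{proof}
Let $C_1$ be a large constant. Where $|q_i|\le C_1\Delta_0$, the multiplier is at most $C\min\{\Delta_0,|s|\}\le C\Delta_0^{1/2}|s|^{1/2}$. By \eqref{eqn:trace} and \eqref{eqn:slack}, this part of $\A$ contributes at most $C\Delta^{1/2}\K$.

Now restrict to $\alpha_i=\alpha$ and $P\le|q_i|\le2P$, for a dyadic $P\ge C_1\Delta_0$. The multiplier is at most $CP$, and we may assume $P^{z_\alpha}\le C_0\Delta$. Fix $\beta,\gamma$ with $\kappa_{\alpha\beta\gamma}\ne0$, and write $s'=s^i_{\beta\gamma}(p)$. The map $(s,p)\mapsto s'$ is injective and preserves measure. So, by Cauchy-Schwarz, if for each $s$ we restrict $p$ to a set of measure at most $\rho$, and this forces $s'$ into a set $A'$, the contribution to the norm of $T_i$ is at most
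\begin{equation}\label{eqn:piece}
CP\rho^{1/2}\|f_{n+1}\|_{A'} .
\end{equation}

\emph{Case $\beta\ne\gamma$.} The function $p\mapsto\Omega(s')$ is affine with slope $v_\beta-v_\gamma\neq0$ on each of at most two intervals. So the set where $|\Omega(s')|\le\Delta'$ has measure at most $C\Delta'$.

For the part where $|\Omega(s')|\le\Delta_0$ we use $|s'|\ge P/2$ and \eqref{eqn:bare}. Then \eqref{eqn:piece} is at most $C\Delta_0^{1/2}\B\le C\Delta^{1/2}\K$. For the part where $\Delta'\le|\Omega(s')|\le2\Delta'$, with $\Delta'\ge\Delta_0$ dyadic, we use \eqref{eqn:H2}. Then \eqref{eqn:piece} is $\lesssim P\K\le C\Delta^{1/2}\K$.

\emph{Case $\beta=\gamma$.} Here $\beta\in I_\alpha$, and $\beta\ne\alpha$ by \eqref{eqn:assump}. If $|p|\le P^{1/z_\beta}$, then
\[
|\Omega(s')|=|\Omega(s)+(v_\beta-v_\alpha)q_i|\ge cP\ge\Delta_0,
\]
provided $C_1$ is large enough. By \eqref{eqn:H2}, this range contributes $\lesssim P\cdot P^{1/(2z_\beta)}P^{-1/2}\K$. By \eqref{eqn:H1}, the range $P'\le|p|\le2P'$, for dyadic $P'\ge P^{1/z_\beta}$, contributes $\lesssim P\,(P')^{(1-z_\beta)/2}\K$. Since $z_\alpha\le1+1/z_\beta$, the total is
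\[
\lesssim P^{(1+1/z_\beta)/2}\K\le P^{z_\alpha/2}\K\le C\Delta^{1/2}\K .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:merge}
Let $A\subset\A$ and $i<j$, and let $c>0$ be fixed. Then $\|M_{ij}\|_A\lesssim\Delta^{1/2}\K$ in each of the following two situations.
\begin{enumerate}
\item[(a)] Every $s\in A$ has a particle $l\notin\{i,j\}$ with $|q_l|^{z_{\alpha_l}}\ge c\Delta$.
\item[(b)] We have $|\Omega|\ge\Delta$ on $A$, and \eqref{eqn:H1} holds at all scales above $\lambda^\delta\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix the types of all the particles, and fix $\gamma$ with $\kappa_{\alpha_i\alpha_j\gamma}\neq0$. Write $s'=s^\gamma_{ij}$ and $q=q_i+q_j$. We parametrize $s$ by $s'$ and $q_i$.

Suppose $\alpha_i\ne\alpha_j$. For fixed $s'$, the mismatch $\Omega(s)$ is affine in $q_i$ with non-zero slope, so $q_i$ ranges over a set of measure at most $C\Delta$. The multiplier is at most $C|s'|$, and \eqref{eqn:bare} gives the bound $C\Delta^{1/2}\B$.

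Suppose $\alpha_i=\alpha_j=\beta$. Then $\beta\in I_\gamma$ and $\gamma\ne\beta$. For fixed $s'$, the momentum $q_i$ ranges over a set of measure at most $C\Delta^{1/z_\beta}\le C\Delta^{1/2}$. The multiplier equals $\Omega(s')-v_\gamma q$, and
\[
\Omega(s')=\Omega(s)+(v_\gamma-v_\beta)q .
\]
Where $|\Omega(s')|\ge\frac12|v_\gamma-v_\beta||q|$, the multiplier is at most $C|\Omega(s')|$. By \eqref{eqn:crude} with $P=C\Delta^{1/2}$, and \eqref{eqn:slack}, this part contributes
\[
\lesssim\Delta^{1/4}\big(\Delta^{1/4}+\lambda^{1/2}\big)\B\le2\Delta^{1/2}\B .
\]
On the remaining part, $|q|$ is comparable to $|\Omega(s)|$, so the multiplier is at most $C\Delta$. This part contributes at most $C\Delta^{1+1/(2z_\beta)}\|f_{n-1}\|_{A'}$, where $A'$ is the set of the corresponding states $s'$.

In situation (a), $\Gamma\ge c\Delta$ on $A'$. By \eqref{eqn:level} the contribution is $\lesssim\Delta^{1/2+1/(2z_\beta)}\K$. In situation (b), the merged particle has type $\gamma$ and $|q|\ge c'\Delta$ on $A'$, for a constant $c'>0$. By \eqref{eqn:H1} the contribution is $\lesssim\Delta^{1+1/(2z_\beta)-z_\gamma/2}\K$. This is at most $\Delta^{1/2}\K$, because $z_\gamma\le1+1/z_\beta$.
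\end{proof}

The next lemma isolates the term in which a pair merges again.

\begin{lem}\label{lem:parent}
Fix a type $\beta$ and $n\ge2$. Let $A\subset\A$ consist of states with $\alpha_1=\alpha_2=\beta$ and $|q_1|,|q_2|\ge\frac12\Delta^{1/z_\beta}$. Then $\|M_{12}\|_A\lesssim\Delta^{1/2}\K$.
\end{lem}

\begin{proof}
We estimate all the other terms in \eqref{eqn:hierA}. On $A$ we have $|\Omega|\le C_0\Delta$ and $\Gamma\ge\Delta/4$, so $\|\Omega f_n\|_A\lesssim\Delta^{1/2}\K$ by \eqref{eqn:level}. The $T_i$ are bounded by Lemma \ref{lem:split}. If $\{i,j\}\ne\{1,2\}$, then one of the first two particles takes no part in $M_{ij}$, and Lemma \ref{lem:merge}(a) applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}

\emph{Step 1: \eqref{eqn:H1} holds for all $\Delta$ in the range \eqref{eqn:range}.} If $z_\alpha=2$, this is \eqref{eqn:bare}. Otherwise, choose $\beta\in I_\alpha$ with $z_\alpha=1+1/z_\beta$, and put $P:=\Delta^{1/z_\beta}$, so that
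\begin{equation}\label{eqn:P}
\Delta^{z_\alpha}=\Delta P .
\end{equation}
By a dyadic decomposition, it suffices to bound $f_n$ on $\{\alpha_1=\alpha,\ \Delta\le|q_1|\le2\Delta\}$. The part of this set where $|s|\ge\Delta^{z_\alpha/2}$ is handled by \eqref{eqn:bare}.

Let $c_0$ be half the smallest of the numbers $v_\gamma$ and $|v_\gamma-v_{\gamma'}|$, $\gamma\neq\gamma'$. By \eqref{eqn:crude} and \eqref{eqn:slack},
\begin{equation}\label{eqn:off}
\|f_n\|_{\{|s|\le\Delta^{z_\alpha/2},\ |\Omega|\ge c_0\Delta\}}\lesssim\Delta^{-1}\big(\Delta^{z_\alpha/4}+\lambda^{1/2}\big)\B\lesssim\Delta^{-z_\alpha/2}\K,
\end{equation}
where we used $z_\alpha\ge\frac43$. This holds whatever the types of the particles. It remains to consider
\[
A_0:=\big\{\alpha_1=\alpha,\ \Delta\le|q_1|\le2\Delta,\ |s|\le\Delta^{z_\alpha/2},\ |\Omega|\le c_0\Delta\big\}.
\]

For $s\in A_0$ and $p\in[P,2P]$, let $s':=s^1_{\beta\beta}(p)$. The two new particles have momenta between $P/2$ and $3P$ in absolute value. Every other particle has level at most $\Delta^{(3/4)(3/2)}\le\Delta$. Also $|\Omega(s')|\le C\Delta$. So Lemma \ref{lem:parent} applies to the set of these states $s'$. On this set,
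\begin{equation}\label{eqn:parent}
M_{12}(s')=\big(\Omega(s)-v_\alpha q_1\big)\,v_\beta^2\sum_\gamma\kappa_{\gamma\beta\beta}\,f_n(s^\gamma),
\end{equation}
where $s^\gamma$ is $s$ with the type of its first particle changed to $\gamma$. The right side does not depend on $p$, and its first factor is at least $c_0\Delta$ in absolute value. Hence, by Lemma \ref{lem:parent} and \eqref{eqn:P},
\[
\Big\|\sum_\gamma\kappa_{\gamma\beta\beta}f_n(s^\gamma)\Big\|_{A_0}\lesssim\frac{\Delta^{1/2}\K}{\Delta P^{1/2}}=\Delta^{-z_\alpha/2}\K .
\]
For $\gamma\ne\alpha$ we have $|\Omega(s^\gamma)|\ge c_0\Delta$, so these terms are bounded by \eqref{eqn:off}. Since $\kappa_{\alpha\beta\beta}\ne0$, we conclude that $\|f_n\|_{A_0}\lesssim\Delta^{-z_\alpha/2}\K$.

\medskip
\emph{Step 2: \eqref{eqn:H2} holds for $\lambda^\delta\Delta_0\le\Delta\le\Delta_0$.} It suffices to bound $f_n$ on $\{\Delta\le|\Omega|\le2\Delta\}$. The part of this set where $\Gamma\ge\Delta$ is handled by \eqref{eqn:level}. The rest is a subset $A$ of $\A$, with $C_0=2$. By Step 1, Lemma \ref{lem:merge}(b) applies to it. Together with \eqref{eqn:hierA} and Lemma \ref{lem:split}, this gives
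\[
\Delta\|f_n\|_A\le\|\Omega f_n\|_A\lesssim\Delta^{1/2}\K .
\]

\medskip
We have passed from $\Delta_0$ to $\lambda^\delta\Delta_0$ without changing $\K$. Starting from $\Delta_0=\lambda^{5\delta}$, we reach $\Delta_0=\lambda$ after fewer than $1/\delta$ steps. Each step raises the degree by a bounded amount, so for a given $n$ only finitely many degrees are used. The proposition follows on taking $3\delta<\eps$. \qed

\medskip
\remark Since \eqref{eqn:H1} and \eqref{eqn:H2} now hold with $\Delta_0=\lambda$, Lemma \ref{lem:parent} is available with $\Delta=\lambda$. We will use this in the next section.

\section{Fluctuation exponents}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:tech}}

Take $\alpha_0=\alpha$. We keep the notation $\K$ and $\lesssim$, with $\delta$ arbitrarily small. For \eqref{eqn:R} we take $\omega=v_\alpha k$, so that $\B^2\to R_\alpha(k,\lambda)$ as $\eta\to0$.

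\paragraph{Upper bound.} The bound $R_\alpha\le2\lambda$ is contained in \eqref{eqn:B}. Next, $\B^2=\lambda\Re\langle\bar Y,\zeta\rangle$, and $\bar Y$ is a combination of the polynomials $U((x,\alpha))$ whose coefficients are bounded in $\ell^2$. We apply \eqref{eqn:hier} with $n=1$ and $\alpha_1=\alpha$. For such states $|\Omega|\le C\eta$ and $|s|\le2|k|$, so
\begin{equation}\label{eqn:up}
\B^2\le C\big(\eta+\|T_1\|_{\{\alpha_1=\alpha\}}+|k|\ell\B\big).
\end{equation}
The multiplier of $T_1$ is $-v_\alpha k$. By Proposition \ref{prop:apriori} and \eqref{eqn:bare},
\[
\big\|(\lambda+|\Omega|+\Gamma)^{1/2}f_2\big\|\lesssim\K .
\]
By Cauchy-Schwarz, the term of $T_1$ indexed by $(\beta,\gamma)$ therefore has norm $\lesssim|k|J_{\beta\gamma}^{1/2}\K$, where
\[
J_{\beta\gamma}:=\sup_s\int\frac{\d p}{(\lambda+|\Omega|+\Gamma)(s^1_{\beta\gamma}(p))} .
\]

If $\beta\neq\gamma$, the mismatch is piecewise affine in $p$ with non-zero slope, so $J_{\beta\gamma}\le C\ell^2$.

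If $\beta=\gamma\in I_\alpha$ and $\eta$ is small compared to $|k|$, the denominator is at least $c(\lambda+|k|+|p|^{z_\beta})$. Indeed, either $|\Omega|=|v_\beta q_1-v_\alpha k|\ge c|k|$, or $q_1-p$ must be reduced modulo $2\pi$, in which case one of the two momenta is at least $\pi/2$ in absolute value. Thus
\[
J_{\beta\beta}\le C(\lambda+|k|)^{1/z_\beta-1}\le C(\lambda+|k|)^{z_\alpha-2}.
\]

Since $k^2\le Cr_\alpha$, \eqref{eqn:up} becomes $\B^2\lesssim\eta+r_\alpha^{1/2}\K$. Letting $\eta\to0$ gives $R_\alpha\lesssim\lambda^{-6\delta}r_\alpha$.

\paragraph{Lower bound.} We claim that
\begin{equation}\label{eqn:low}
r_\alpha^{1/2}\|f_1\|_{\{\alpha_1=\alpha\}}\lesssim\K .
\end{equation}
If $z_\alpha=2$, this is \eqref{eqn:bare}. If $|k|\ge2\lambda$, it is \eqref{eqn:H1} with $\Delta=|k|/2$.

Otherwise, choose $\beta\in I_\alpha$ with $z_\alpha=1+1/z_\beta$, and put $P=\lambda^{1/z_\beta}$. Apply Lemma \ref{lem:parent} with $\Delta=\lambda$ to the states $((\beta,p),(\beta,q-p))$, where $p\in[P,2P]$ and $|q-k|\le\eta$. The multiplier of $M_{12}$ is $-v_\alpha k$, so
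\[
|k|P^{1/2}\Big\|\sum_\gamma\kappa_{\gamma\beta\beta}f_1((\gamma,\cdot))\Big\|\lesssim\lambda^{1/2}\K .
\]
The kernel $Y_1$ vanishes on types $\gamma\ne\alpha$. By \eqref{eqn:bare}, those types contribute at most $C|k|\lambda^{-1/2}\B\le C\lambda^{1/2}\B$ to the left side. Since $r_\alpha$ is comparable to $k^2P/\lambda$ in this range, \eqref{eqn:low} follows.

By \eqref{eqn:bare}, $\|f_1\|_{\{\alpha_1=\alpha\}}\ge\sigma_\alpha^{-1}-C\lambda^{-1/2}\B$. So either $\B^2\ge c\lambda$, or \eqref{eqn:low} gives $r_\alpha\lesssim\lambda^{-6\delta}\B^2$. Letting $\eta\to0$ completes the proof of \eqref{eqn:R}.

\paragraph{Damping.} Now let $|k|\ge\lambda$ and let $\omega$ be arbitrary. Let $w$ be the kernel $\langle f,U((x,\alpha))\rangle$, so that $|\langle\bar Y,f\rangle|\le C\|w\|$. Below, $f_1$ is restricted to type $\alpha$. Lemma \ref{lem:diagram} does not use \eqref{eqn:omega}, and it gives
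\begin{equation}\label{eqn:w}
\|w-f_1\|\le C\ell|k|^{-1/2}\B .
\end{equation}
If \eqref{eqn:omega} holds, then $\|f_1\|\lesssim|k|^{-z_\alpha/2}\K$ by \eqref{eqn:low}.

If \eqref{eqn:omega} fails, we use \eqref{eqn:exact} with $n=1$, which reads
\[
-\i\omega w+v_\alpha(1-\e^{-\i q})f_1=\lambda\langle\zeta,U\rangle .
\]
Here $|v_\alpha(1-\e^{-\i q})|\le|\omega|/2$. With \eqref{eqn:w}, this yields $\|w\|\le C\ell|k|^{-1/2}\B+C\lambda^{1/2}|k|^{-1}\B\le C\ell|k|^{-1/2}\B$.

In both cases $\|w\|\lesssim|k|^{-z_\alpha/2}\K$. Since $\B^2\le2\lambda$, letting $\eta\to0$ gives \eqref{eqn:G}. \qed

\subsection{Proof of Theorems \ref{thm:height} and \ref{thm:corr}}

Let $g(k,t):=1-\Re\big(\e^{\i kv_\alpha t}\hat S_\alpha(k,t)\big)$, so that
\[
\lambda\int_0^\infty\e^{-\lambda t}g(k,t)\,\d t=\lambda^{-1}R_\alpha(k,\lambda).
\]
By stationarity, $t\mapsto\e^{\i kv_\alpha t}\hat S_\alpha(k,t)$ is a positive definite function equal to $1$ at $t=0$. Hence $\psi=g(k,\cdot)^{1/2}$ satisfies
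\begin{equation}\label{eqn:subadd}
|\psi(t+r)-\psi(t)|\le\psi(r),\qquad t,r\ge0 .
\end{equation}
This property is preserved under pointwise limits and under taking $L^2$ norms in $k$. The decay of $S_\alpha$ noted in Section \ref{sec:model} also gives $g(k,t)\le Ck^2(1+t)^3$, which justifies the limits below.

\paragraph{Height function.} Let
\[
\psi(t)^2:=\int_{-\pi}^\pi\frac{g(k,t)}{1-\cos k}\,\frac{\d k}{2\pi}.
\]
If $t=\sigma_\alpha^2N$, then $g(k,t)=\sum_x(1-\cos k(x-N))S_\alpha(x,t)$. So by Lemma \ref{lem:var}, $\sigma_\alpha^2\psi(t)^2=\Var(e_\alpha\cdot W_{N,t})$. By \eqref{eqn:R},
\[
\lambda\int_0^\infty\e^{-\lambda t}\psi(t)^2\,\d t=\lambda^{o(1)}\int_0^\pi\min\Big\{\frac1{k^2},\frac{(k+\lambda)^{z_\alpha-2}}\lambda\Big\}\,\d k=\lambda^{-1/z_\alpha+o(1)},
\]
the main contribution coming from $k$ of order $\lambda^{1/z_\alpha}$. Theorem \ref{thm:height} now follows from Proposition \ref{prop:taub}.

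\paragraph{Second moment.} Let $\psi(t)^2:=\sum_x(x-v_\alpha t)^2S_\alpha(x,t)=\lim_{k\to0}2g(k,t)/k^2$. By \eqref{eqn:R},
\[
\lambda\int_0^\infty\e^{-\lambda t}\psi(t)^2\,\d t=\lim_{k\to0}\frac{2R_\alpha(k,\lambda)}{\lambda k^2}=\lambda^{z_\alpha-3+o(1)} .
\]
Proposition \ref{prop:taub} gives \eqref{eqn:moment}.

\paragraph{Relaxation time.} Take $\lambda=\min\{1/t,\lambda_0\}$. By \eqref{eqn:a-upper} below and $r_\alpha\le|k|^{z_\alpha}$, we have $g(k,t)\le Ct^{1+\eps}|k|^{z_\alpha}$. Since $|\hat S_\alpha|\le1$, the square of the left side of \eqref{eqn:frozen} is at most $2g(k,t)$. This proves \eqref{eqn:frozen}.

The estimate \eqref{eqn:damped} is trivial if $|k|<\lambda$, so assume $|k|\ge\lambda$. The Fourier transform of $r\mapsto\e^{-\lambda|r|}\hat S_\alpha(k,r)$ on $\rr$ is $2\lambda^{-1}\Re G_\alpha(k,\lambda,\cdot)$. It is non-negative and has integral $2\pi$. By Plancherel's theorem,
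\[
\lambda\int_\rr\e^{-2\lambda|r|}|\hat S_\alpha(k,r)|^2\,\d r\le2\sup_\omega|G_\alpha(k,\lambda,\omega)| ,
\]
and \eqref{eqn:damped} follows from \eqref{eqn:G}. \qed

\appendix
\section{Pointwise estimates from Laplace transforms}\label{a:taub}

\begin{prop}\label{prop:taub}
Let $\psi\ge0$ be a continuous function on $[0,\infty)$ satisfying \eqref{eqn:subadd}. Then for $\lambda\le1/t$,
\begin{equation}\label{eqn:a-upper}
\psi(t)^2\le\frac{4\e}{t}\int_0^\infty\e^{-\lambda r}\psi(r)^2\,\d r .
\end{equation}
If $\lambda\int_0^\infty\e^{-\lambda r}\psi(r)^2\,\d r=\lambda^{-2a+o(1)}$ as $\lambda\to0$ for some $a>0$, then $\psi(t)=t^{a+o(1)}$ as $t\to\infty$.
\end{prop}

\begin{proof}
Average the inequality $\psi(t)^2\le2\psi(r)^2+2\psi(t-r)^2$ over $r\in[0,t]$. This gives \eqref{eqn:a-upper}, and hence the upper bound $\psi(t)\le t^{a+o(1)}$.

For the lower bound, \eqref{eqn:subadd} implies that for all $r\ge0$,
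\[
\psi(r)\le\frac rt\,\psi(t)+\sup_{r'\le t}\psi(r') .
\]
Take the $L^2$ norm with respect to $\lambda\e^{-\lambda r}\d r$, with $\lambda=t^{-1-\eps}$. We find
\[
t^{(1+\eps)a+o(1)}\le2t^\eps\psi(t)+t^{a+o(1)} .
\]
Hence $\psi(t)\ge t^{a-\eps}$ for large $t$.
\end{proof}

\end{document}
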